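# Uniqueness for the normalized p(x)-Laplace equation and nonuniqueness for the normalized p-Poisson equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the comparison principle for $\Delta^N_{p(x)}u=0$ in every dimension, for all exponents $1<p(x)<\infty$ of class $W^{1,2n}_{\rm loc}$, in particular for all Lipschitz exponents. This settles a uniqueness problem of Juutinen, Lukkari and Parviainen. The proof carries a small-measure argument for noncoercive convection equations over to viscosity solutions. We also show that the result fails with a source term. For every constant $p\ne2$ and every $n\ge2$, there is $f\in C_c^\infty$ for which $\Delta_p^Nu=f$ has a continuum of solutions with zero boundary values. This answers a question of Peres and Sheffield.

## 1. Introduction

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be bounded and open. Write $\hat q=q/|q|$ for $q\ne0$. The operator

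$$\Delta^N_{p(x)}u=\Delta u+(p(x)-2)\frac{D^2u\,\nabla u\cdot\nabla u}{|\nabla u|^2}$$

governs tug-of-war games with noise [PS, AHP]. It is discontinuous where $\nabla u=0$ and has no zeroth-order term, so the usual comparison theorems do not apply.

### Previous results

**Variable exponent.** For constant $p$, comparison for $\Delta_p^Nu=0$ is due to Juutinen, Lindqvist and Manfredi [JLM]. Barles and Busca [BB] treat a general class of translation-invariant equations.

For variable $p$, Juutinen, Lukkari and Parviainen [JLP, §8] proved comparison between a subsolution and a *strict* supersolution, and left uniqueness open. For Lipschitz $p$, Siltakoski identified viscosity solutions with weak solutions of the strong $p(x)$-Laplace equation of Adamowicz and Hästö [S1]. He also proved comparison when a strictly monotone zeroth-order term is added [S2]. Both papers record uniqueness as open.

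**Source terms.** For constant $p$, solutions of $\Delta_p^Nu=f$ are unique if $f>0$ or $f<0$ [LW]. For $p=\infty$, uniqueness can fail if $f$ changes sign [PSSW]. Peres and Sheffield [PS, §6] asked whether it also fails for finite $p$.

These questions appear in the first two items of Parviainen's list of open problems [P, §7]. To my knowledge both have remained open, even for smooth $p$ and $f$.

### New results

Consider

$$F(x,q,X)=\operatorname{tr}\big(A(x,\hat q)X\big)+|q|\,H(x,\hat q),\qquad q\ne0,$$

where $A$ is a symmetric matrix and $H$ is a scalar. We assume the following.

**(H)** There is a continuous map $P\in W^{1,2n}_{\rm loc}(\Omega;\mathbb R^d)$ such that, for each compact $D\subset\Omega$, some $L\ge1$ satisfies

$$L^{-1}I\le A(x,e)\le LI,\qquad |H(x,e)|\le L,$$

$$|A(x,e)-A(y,e')|+|H(x,e)-H(y,e')|\le L\big(|P(x)-P(y)|+|e-e'|\big)$$

for all $x,y\in D$ and all unit vectors $e,e'$.

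An upper semicontinuous function $u$ is a *subsolution* of $F=0$ if $F(x,\nabla\varphi(x),D^2\varphi(x))\ge0$ whenever $\varphi\in C^2$, $u-\varphi$ has a local maximum at $x$, and $\nabla\varphi(x)\ne0$. Supersolutions are defined symmetrically. Nothing is required when $\nabla\varphi(x)=0$, so the next theorem also covers the more demanding definitions in use.

**Theorem 1.** *Assume (H). Let $u,-v:\overline\Omega\to\mathbb R$ be upper semicontinuous, with $u$ a subsolution and $v$ a supersolution of $F=0$ in $\Omega$. Then*

$$\max_{\overline\Omega}(u-v)=\max_{\partial\Omega}(u-v).$$

Taking $A=I+(p(x)-2)e\otimes e$, $H=b(x)\cdot e$ and $P=(p,b)$ gives the following.

**Corollary.** *Let $p:\Omega\to(1,\infty)$ and $b:\Omega\to\mathbb R^n$ be continuous and of class $W^{1,2n}_{\rm loc}$, for example locally Lipschitz. Then*

$$\Delta^N_{p(x)}u+b\cdot\nabla u=0$$

*has at most one viscosity solution in $C(\overline\Omega)$ with given boundary values.*

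No smallness of $\nabla p$, $b$ or $\Omega$ is assumed, and there is no condition on the critical set of $u$.

By [S1], if $p$ is Lipschitz and $\inf p>1$, uniqueness follows also for weak solutions in $C(\overline\Omega)$ of the strong $p(x)$-Laplace equation. For exponents as in the corollary, the limit of the game values in [AHP] does not depend on the subsequence.

For the second theorem we use the standard, more demanding definition. A continuous function $U$ is a *viscosity solution* of $\Delta_p^NU=f$ if the following holds. Whenever $\varphi\in C^2$ and $U-\varphi$ has a local maximum at $x$, there is a unit vector $e$ with $\nabla\varphi(x)=|\nabla\varphi(x)|e$ and

$$\Delta\varphi(x)+(p-2)D^2\varphi(x)e\cdot e\ge f(x).\tag{1}$$

At local minima the same is required with $\le$.

**Theorem 2.** *Let $1<p<\infty$, $p\neq2$, and let $\Omega$ be a bounded smooth domain. There are a sign-changing $f\in C_c^\infty(\Omega)$, a point $x_0\in\Omega$ and $m>0$ such that, for every $\ell\in[-m,0]$, the problem*

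$$\Delta_p^NU=f\ \text{ in }\Omega,\qquad U=0\ \text{ on }\partial\Omega$$

*has a viscosity solution $U\in C(\overline\Omega)$ with $U(x_0)=\ell$.*

The range of $p$ and $n$ is optimal, since the equation is linear if $p=2$ or $n=1$. We do not address exponents that are merely continuous, or sources $f\ge0$ that vanish on part of $\Omega$.

### The idea

Casas, Mateos and Rösch [CMR, Theorem 2.2 and Lemma 2.8], adapting [GT, Theorem 8.1], prove comparison for semilinear equations with an arbitrarily large convection term. They localize near the maximum of the difference of two solutions and discard the set where the maximum is attained. What remains has arbitrarily small measure, even if the maximum set is large. On this remainder the convection coefficient has small integral norm, and ellipticity absorbs it.

We use the same principle after doubling variables. We arrange that one of the two points of a maximizing pair lies near the maximum set but outside it. A convex Monge–Ampère barrier, which replaces the Sobolev inequality in [CMR], then absorbs the errors on this small set.

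The barrier enters as a variable radius, a device from Caffarelli's free boundary theory [C]. The use of the strong maximum principle in Step 2 below follows an idea of [BB].

## 2. Two lemmas

**Lemma 1.** *Let $E\subset\overline B_R$ be compact, let $g\ge0$ be continuous on $E$, and let $\theta>0$ satisfy $\int_Eg^n<\theta^n$. Then there is a smooth convex function $\psi\le0$ on $B_{2R}$ with*

$$\Delta\psi\ge g\ \text{ on }E,\qquad |\psi|+|\nabla\psi|\le C(n,R)\,\theta\ \text{ on }\overline B_R.$$

*Proof.* Choose a smooth $G>0$ on $\overline B_{2R}$ with $G\ge g^n$ on $E$ and $\int_{B_{2R}}G<\theta^n$. By [CNS], the problem

$$\det D^2\psi=G\ \text{ in }B_{2R},\qquad\psi=0\ \text{ on }\partial B_{2R}$$

has a convex solution in $C^\infty(\overline B_{2R})$. The arithmetic–geometric mean inequality gives $\Delta\psi\ge nG^{1/n}\ge g$ on $E$.

Let $M=\max|\psi|$. As in Alexandrov's estimate, $\nabla\psi(B_{2R})$ contains the ball of radius $M/(4R)$ about the origin. Hence $|B_1|(M/4R)^n\le\int G<\theta^n$. Convexity gives $|\nabla\psi|\le M/R$ on $\overline B_R$. ∎

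**Lemma 2 (Hopf).** *Under (H), a subsolution is constant near any point of local maximum. A supersolution is constant near any point of local minimum.*

*Proof.* Suppose $u\le u(z)=0$ in $B_{3r}(z)\Subset\Omega$, but $u<0$ somewhere in $B_r(z)$. Since $\{u<0\}$ is open, there is a closed ball $\overline B_t(z')\subset B_{3r}(z)$ on which $u<0$ except at one boundary point $x_1$, where $u(x_1)=0$.

Put $\varphi(x)=e^{-\alpha t^2}-e^{-\alpha|x-z'|^2}$. For large $\alpha$, we have $\nabla\varphi\ne0$ and $F(x,\nabla\varphi,D^2\varphi)<0$ on a small closed ball $B'$ centered at $x_1$.

For small $\epsilon>0$, the function $u-\epsilon\varphi$ is negative on $\partial B'$ and vanishes at $x_1$. It therefore has an interior maximum, contradicting the subsolution property. The second statement is symmetric. ∎

## 3. Proof of Theorem 1

Suppose that $\max_{\overline\Omega}(u-v)>\max_{\partial\Omega}(u-v)$.

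### Step 1. Making both functions constant on the maximum set

The functions

$$M(\lambda)=\max_{\overline\Omega}(\lambda u-v),\qquad M_\partial(\lambda)=\max_{\partial\Omega}(\lambda u-v)$$

are finite and convex on $(0,\infty)$. Choose $\lambda$ near $1$ such that $M$ is differentiable at $\lambda$ and $M(\lambda)>M_\partial(\lambda)$. The set $K$ of maximum points of $\lambda u-v$ is a nonempty compact subset of $\Omega$.

For $x\in K$ and all $\lambda'>0$ we have $M(\lambda')\ge M(\lambda)+(\lambda'-\lambda)u(x)$. Thus $u(x)=M'(\lambda)$. So $u$, and hence $v$, is constant on $K$.

Sub- and supersolutions are preserved by adding constants and by multiplying by positive constants. We may therefore assume

$$u\le v\ \text{ on }\overline\Omega,\qquad K=\{u=v\},\qquad u=v=0\ \text{ on }K.\tag{2}$$

Let $K_\delta=\{x:\operatorname{dist}(x,K)\le\delta\}$. Fix $\delta_0>0$ with $D=K_{2\delta_0}\subset\Omega$, and take $L$ from (H). Since $K$ is compact,

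$$|K_\delta\setminus K|\to0\quad\text{as }\delta\to0.\tag{3}$$

### Step 2. Choosing a scale

Define

$$\mu(r)=\max\{u(x)-v(y):x,y\in\overline\Omega,\ |x-y|\le r\}.$$

This function is nonnegative and nondecreasing. By semicontinuity, $\mu(r)\to0$ as $r\to0$.

We claim that $\mu(r)>0$ for every $r>0$. Otherwise, by (2), each point of $K$ is a local maximum of $u$ and a local minimum of $v$. Lemma 2 then makes $K$ open in $\mathbb R^n$, which is impossible.

For each $\delta\in(0,\delta_0)$ we can thus choose $r\in(0,\delta/10)$ such that:

* **(a)** $0<\mu(2r)<\mu(4r)$;
* **(b)** if $x,y\in\overline\Omega$, $|x-y|\le10r$ and $u(x)\ge v(y)$, then $x,y\in K_\delta$.

Indeed, (a) holds for arbitrarily small $r$, because $\mu$ is positive and tends to zero. Property (b) holds for all small $r$, by compactness, semicontinuity and (2).

### Step 3. A barrier on a set of small measure

Put

$$E=\{x\in K_\delta:\ u(x)\ge\tfrac12\mu(2r)\ \text{ or }\ v(x)\le-\tfrac12\mu(2r)\}.$$

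This set is compact, and it is disjoint from $K$ by (2). Hence $|E|\to0$ as $\delta\to0$, by (3).

On $K_\delta$ define the continuous function

$$\omega(x)=1+r^{-1}\max_{|y-x|\le10r}|P(y)-P(x)|.$$

Morrey's inequality gives $\omega(x)^{2n}\le C\big(1+r^{-n}\int_{B_{10r}(x)}|\nabla P|^{2n}\big)$. By Fubini's theorem and the absolute continuity of the integral on $D$,

$$\int_E\omega^{2n}\le C|E|+C\sup_{|z|\le10r}\int_{E+z}|\nabla P|^{2n}\longrightarrow0\quad\text{as }\delta\to0.$$

Let $N=N(n,L)$ be a large constant, to be fixed in Step 6. Apply Lemma 1 with $g=N\omega^2$ and a fixed ball $B_R\supset\overline\Omega$. For small $\delta$, the smooth convex function $\rho=1+\psi$ satisfies

$$\tfrac12\le\rho\le1\ \text{ and }\ |\nabla\rho|\le1\ \text{ on }\overline\Omega,\qquad\Delta\rho\ge N\omega^2\ \text{ on }E.\tag{4}$$

### Step 4. Doubling the variables

Fix $0<c<r(\mu(4r)-\mu(2r))$ and set

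$$\Psi(x,y)=\frac{|x-y|}{\rho(x)+\rho(y)},\qquad h(s)=\frac{c}{5r-s},\qquad\Phi=h\circ\Psi.$$

Note that $|x-y|/2\le\Psi\le|x-y|$.

Since $h$ blows up at $5r$, the function $u(x)-v(y)-\Phi(x,y)$ attains its maximum over $\{(x,y)\in\overline\Omega\times\overline\Omega:\Psi<5r\}$ at some pair $(\bar x,\bar y)$. Evaluating at a pair that realizes $\mu(4r)$ shows that this maximum exceeds $\mu(2r)$. As $\Phi>0$,

$$u(\bar x)-v(\bar y)>\mu(2r).\tag{5}$$

Writing $s=\Psi(\bar x,\bar y)$, we obtain

$$2r<|\bar x-\bar y|<10r,\qquad r<s<5r.\tag{6}$$

By (b), both points lie in $K_\delta\subset\Omega$. By (5), at least one of them lies in $E$. Put

$$\omega_0=1+r^{-1}|P(\bar x)-P(\bar y)|\le\min\{\omega(\bar x),\omega(\bar y)\}.$$

Then (4) and the convexity of $\rho$ give

$$\Delta\rho(\bar x)+\Delta\rho(\bar y)\ge N\omega_0^2.\tag{7}$$

Next we compute the derivatives of $\Phi$ at $(\bar x,\bar y)$. Let

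$$e=\frac{\bar x-\bar y}{|\bar x-\bar y|},\quad q_1=e-s\nabla\rho(\bar x),\quad q_2=e+s\nabla\rho(\bar y),\quad\kappa=\frac{h'(s)}{\rho(\bar x)+\rho(\bar y)}>0.$$

We have $|q_1-q_2|\le10r$, and $\frac12\le|q_i|\le\frac32$ for small $\delta$.

The function $W(x,y)=|x-y|-s(\rho(x)+\rho(y))$ vanishes at $(\bar x,\bar y)$, and $\Psi=s+W/(\rho(x)+\rho(y))$. At this point, therefore,

$$D\Phi=\kappa DW=\kappa(q_1,-q_2),$$

and the quadratic forms $D^2\Phi$ and $\kappa D^2W$ agree on the hyperplane

$$\Pi=\{(\xi,\eta):q_1\cdot\xi=q_2\cdot\eta\}.$$

By the theorem on sums [CIL, Theorem 3.2], for each $\epsilon>0$ there are $(\kappa q_1,X)\in\overline J^{2,+}u(\bar x)$ and $(\kappa q_2,Y)\in\overline J^{2,-}v(\bar y)$ with

$$\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le D^2\Phi+\epsilon(D^2\Phi)^2.$$

Since $F$ is continuous where $q\ne0$,

$$F(\bar x,\kappa q_1,X)\ge0\ge F(\bar y,\kappa q_2,Y).\tag{8}$$

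For $(\xi,\eta)\in\Pi$, the matrix inequality gives

$$X\xi\cdot\xi-Y\eta\cdot\eta\le\kappa\left[\frac{|\xi-\eta|^2}{|\bar x-\bar y|}-sD^2\rho(\bar x)\xi\cdot\xi-sD^2\rho(\bar y)\eta\cdot\eta\right]+O(\epsilon).\tag{9}$$

Here $O(\epsilon)$ refers to $\epsilon\to0$ with everything else fixed.

### Step 5. Test vectors in the hyperplane

From now on, $C$ depends only on $n$ and $L$. Set

$$A_1=A(\bar x,\hat q_1),\qquad A_2=A(\bar y,\hat q_2),\qquad\sigma_i=A_i^{1/2}.$$

The square root is Lipschitz on matrices $\ge L^{-1}I$, so (H) gives $|\sigma_1-\sigma_2|\le Cr\omega_0$. The vectors $\sigma_1q_1$ and $\sigma_2q_2$ thus have lengths in $[C^{-1},C]$ and differ by at most $Cr\omega_0$.

Let $t=|\sigma_1q_1|/|\sigma_2q_2|$. Rotating in a plane that contains both vectors, we find an orthogonal matrix $Q$ with

$$tQ\sigma_2q_2=\sigma_1q_1,\qquad|t-1|+|Q-I|\le Cr\omega_0.$$

By the uniform continuity of $P$ on $D$, we have $r\omega_0\to0$ as $\delta\to0$. So $\frac12\le t\le2$ for small $\delta$.

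The matrix $\tau=t\sigma_2Q^T$ satisfies

$$\tau\tau^T=t^2A_2,\qquad\tau^Tq_2=\sigma_1^Tq_1,\qquad|\tau-\sigma_1|\le Cr\omega_0.$$

The middle identity says that, for each $j$, the $j$-th columns of $\sigma_1$ and $\tau$ form a pair in $\Pi$.

### Step 6. The contradiction

Sum (9) over these $n$ pairs. Using (6), (7) and $D^2\rho\ge0$, we get

$$\begin{aligned}
\operatorname{tr}(A_1X)-t^2\operatorname{tr}(A_2Y)
&\le\kappa\Big[Cr\omega_0^2-\frac sL\big(\Delta\rho(\bar x)+t^2\Delta\rho(\bar y)\big)\Big]+O(\epsilon)\\
&\le\kappa r\omega_0^2\Big(C-\frac N{4L}\Big)+O(\epsilon).
\end{aligned}$$

For the first-order terms, (H) gives

$$\big|\,|q_1|H(\bar x,\hat q_1)-t^2|q_2|H(\bar y,\hat q_2)\big|\le Cr\omega_0\le Cr\omega_0^2.$$

Combining these estimates with (8) yields

$$0\le F(\bar x,\kappa q_1,X)-t^2F(\bar y,\kappa q_2,Y)\le\kappa r\omega_0^2\Big(C_0-\frac N{4L}\Big)+O(\epsilon),$$

where $C_0=C_0(n,L)$. Choose first $N>4LC_0$, then $\delta$ small enough for Steps 3–5, and finally let $\epsilon\to0$. This is a contradiction. ∎

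## 4. Proof of Theorem 2

After a translation and a dilation, we may assume $\overline B_1\subset\Omega$. We take $x_0=0$.

The construction rests on the fact that, for $p\ne2$, the normalized $p$-Laplacian of a compactly supported radial bump can have positive integral. A sum $u$ of many tiny bumps then solves an equation whose source $f$ has positive local average. A function $v$ with a much larger gradient responds to $f$ almost linearly, as in periodic homogenization. The positive average allows $v$ to be a supersolution whose value at $0$ lies below its boundary values.

### Step 1. The bump

Choose a smooth $\beta_0$ with $\beta_0=1$ on $[0,\frac18]$, $\beta_0'<0$ on $(\frac18,\frac14)$, and $\beta_0=0$ on $[\frac14,\infty)$. For a real constant $c_*$, put

$$\beta(y)=c_*\beta_0(|y|),\qquad\Gamma(y)=\Delta\beta(y)+(p-2)c_*\beta_0''(|y|).$$

Both functions are smooth and supported in $\overline B_{1/4}$. Integration by parts gives

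$$\int_{\mathbb R^n}\Gamma=c_*(p-2)(n-1)|S^{n-1}|\int_0^\infty(-\beta_0'(t))\,t^{n-2}\,dt.$$

Since $p\ne2$ and $n\ge2$, we can choose $c_*$ so that $\int\Gamma=1$.

For every real $\alpha$, we have $\Delta_p^N(\alpha\beta)=\alpha\Gamma$ wherever $\nabla(\alpha\beta)\ne0$. At all other points, both $D^2(\alpha\beta)$ and $\alpha\Gamma$ vanish.

With $t=|y|$ and $\nu=(n-1)/(p-1)$, we also have $\Gamma=c_*(p-1)t^{-\nu}(t^\nu\beta_0')'$. Hence $\Gamma$ changes sign.

### Step 2. The corrector

The periodic function $\Gamma_\#(y)=\sum_{z\in\mathbb Z^n}\Gamma(y-z)$ has mean $1$. Let $\Gamma_j$ be its Fourier coefficients. For $|e|=1$, define

$$\chi(e,y)=-\sum_{j\in\mathbb Z^n\setminus\{0\}}\frac{\Gamma_j\exp(2\pi i\,j\cdot y)}{4\pi^2\big(|j|^2+(p-2)(j\cdot e)^2\big)}.$$

The denominators are at least $4\pi^2\min(1,p-1)|j|^2$, and the $\Gamma_j$ decay faster than any power. So $\chi$ is real, smooth in $(e,y)$, periodic in $y$, and

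$$\Delta_y\chi+(p-2)D_y^2\chi\,e\cdot e=\Gamma_\#-1.\tag{10}$$

### Step 3. A radial profile

For $k\ge0$, let $a_k=2^{-k^2}$ and $S_k=\{2^{-k-1}\le|x|\le2^{-k}\}$. Choose a smooth nondecreasing $\vartheta$ that equals $0$ on $(-\infty,0.6]$ and $1$ on $[0.9,\infty)$.

Define a smooth positive function $J$ on $(0,\infty)$ by $J=1$ on $[1,\infty)$ and

$$J(t)=a_{k+1}+(a_k-a_{k+1})\vartheta(2^kt)\qquad(2^{-k-1}\le t\le2^{-k}).$$

With $\gamma=n/(p-1)$, set

$$V(x)=\int_0^{|x|}t^{-\gamma}J(t)\,dt,\qquad g(x)=(p-1)|x|^{-\gamma}J'(|x|).$$

The radial formula $\Delta_p^NV=(p-1)V''+(n-1)V'/|x|$ gives

$$\Delta_p^NV=g-|x|^{-\gamma-1}J(|x|)\qquad(x\ne0).\tag{11}$$

Since $a_{k+1}\ge4^{-k-1}a_k$, on $S_k$ we have

$$|\nabla V|\ge4^{-k-1}a_k,\qquad\Delta_p^NV\le g-4^{-k-1}a_k,\qquad|D^jV|+|D^jg|\le C_j^{k+1}a_k\quad(j\ge0),\tag{12}$$

with $C_j$ independent of $k$. The function $g_k=g\mathbf 1_{S_k}$ is smooth and supported in $\{0.6\cdot2^{-k}\le|x|\le0.9\cdot2^{-k}\}$.

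### Step 4. A solution and a supersolution

Let $0<\varepsilon<1/10$ and $\varepsilon_k=\varepsilon^{k+1}$. Define

$$\begin{aligned}
u(x)&=\sum_{k\ge0}\sum_{z\in\mathbb Z^n}\varepsilon_k^2\,g_k(\varepsilon_kz)\,\beta(x/\varepsilon_k-z),\\
f(x)&=\sum_{k\ge0}\sum_{z\in\mathbb Z^n}g_k(\varepsilon_kz)\,\Gamma(x/\varepsilon_k-z),\\
v(x)&=V(x)+\sum_{k\ge0}\varepsilon_k^2\,g_k(x)\,\chi(\hat x,x/\varepsilon_k).
\end{aligned}$$

The terms with index $k$ are supported in the interior of $S_k$. The nonzero bumps have pairwise disjoint supports.

On $S_k$, the derivatives of order $j$ of $u$, $f$ and $v$ are bounded by $C(j,\varepsilon)^{k+1}2^{-k^2}$. This decays faster than every power of $|x|$ as $k\to\infty$. Hence all three functions are smooth on $\mathbb R^n$ and vanish to infinite order at $0$. Moreover $u,f\in C_c^\infty(B_1)$.

By Step 1, $f$ changes sign when $\varepsilon$ is small, and

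$$\Delta_p^Nu=f\ \text{ where }\nabla u\ne0,\qquad D^2u=0\ \text{ and }\ f=0\ \text{ where }\nabla u=0.\tag{13}$$

We claim that, for small $\varepsilon$,

$$\nabla v\ne0\quad\text{and}\quad\Delta_p^Nv<f\qquad\text{on }\mathbb R^n\setminus\{0\}.\tag{14}$$

For $|x|\ge1$, this follows from (11), since $v=V$ and $f=g=0$ there.

Let $x\in S_k$ and $y=x/\varepsilon_k$. In what follows, $C$ is independent of $k$ and $\varepsilon$. The chain rule and (12) give $|D^2v|\le C^{k+1}a_k$ and

$$|\nabla v-\nabla V|+\big|D^2v-D^2V-g\,D_y^2\chi(\hat x,y)\big|+|f-g\,\Gamma_\#(y)|\le(C\varepsilon)^{k+1}a_k.$$

For the last term we used that $|x-\varepsilon_kz|\le\varepsilon_k/4$ on the support of the bump indexed by $z$.

For small $\varepsilon$, the lower bound on $|\nabla V|$ shows that $\nabla v\ne0$. It also shows that the direction of $\nabla v$ differs from $\hat x$ by at most $(C\varepsilon)^{k+1}$. Using (10) and (12), we obtain

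$$\begin{aligned}
\Delta_p^Nv&\le\Delta_p^NV+g\,(\Gamma_\#(y)-1)+(C\varepsilon)^{k+1}a_k\\
&\le f-4^{-k-1}a_k+(C'\varepsilon)^{k+1}a_k,
\end{aligned}$$

with $C'$ also independent of $k$ and $\varepsilon$. Fixing $\varepsilon<1/(4C')$ small enough proves (14).

Let $m>0$ be the value of $V$ on $\partial B_1$, and put $w=v-m$. Then

$$u=0<w\ \text{ on }\partial\Omega,\qquad u(0)=0,\qquad w(0)=-m.\tag{15}$$

Thus comparison fails. It remains to produce solutions with the same boundary values.

### Step 5. A continuum of solutions

For $\delta>0$, define

$$T_\delta(q)=\frac{q\otimes q+\delta^2I/n}{|q|^2+\delta^2},\qquad A_\delta=I+(p-2)T_\delta,\qquad\mathcal L_\delta U=\operatorname{tr}\big(A_\delta(\nabla U)D^2U\big).$$

The matrix $T_\delta$ is positive semidefinite with trace $1$. So the eigenvalues of $A_\delta$ lie between $\min(1,p-1)$ and $\max(1,p-1)$.

The Hessians of $u$ and $w$ vanish at their respective critical points. Hence, as $\delta\to0$, the functions $\mathcal L_\delta u$ and $\mathcal L_\delta w$ converge uniformly on $\overline\Omega$ to $\Delta_p^Nu$ and $\Delta_p^Nw$, each taken to be $0$ at critical points. By (13) and (14), there are positive numbers $c_\delta\to0$ with

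$$\mathcal L_\delta u>f-c_\delta,\qquad\mathcal L_\delta w<f+c_\delta\qquad\text{on }\overline\Omega.\tag{16}$$

For fixed $\delta$, the matrix $A_\delta$ is smooth and uniformly elliptic, and $(1+|q|)|DA_\delta(q)|$ is bounded. The classical existence theorem for uniformly elliptic quasilinear equations [GT, §15.5] therefore gives, for each $c\in\mathbb R$, a solution $U_{\delta,c}\in C^2(\overline\Omega)$ of

$$\mathcal L_\delta U=f+c\ \text{ in }\Omega,\qquad U=0\ \text{ on }\partial\Omega.$$

This solution is unique and depends continuously on $c$. Indeed, if $U$ and $U'$ correspond to $c$ and $c'$, then $Z=U'-U$ satisfies

$$\operatorname{tr}\big(A_\delta(\nabla U')D^2Z\big)+\tilde b\cdot\nabla Z=c'-c,\qquad|\tilde b|\le C(\delta)\|D^2U\|_\infty.$$

The linear maximum principle [GT, Theorem 3.7] then gives $\|Z\|_\infty\le C(\delta,U)|c'-c|$.

By (16), neither $u-U_{\delta,-c_\delta}$ nor $U_{\delta,c_\delta}-w$ has an interior maximum, since there the gradients would agree and the Hessians would be ordered. Both functions are nonpositive on $\partial\Omega$. So (15) gives

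$$U_{\delta,-c_\delta}(0)\ge0,\qquad U_{\delta,c_\delta}(0)\le-m.$$

Given $\ell\in[-m,0]$, we can therefore choose $c\in[-c_\delta,c_\delta]$ such that $U_\delta:=U_{\delta,c}$ satisfies $U_\delta(0)=\ell$.

The ellipticity constants and the right-hand sides are bounded uniformly as $\delta\to0$. The Alexandrov estimate and the global Krylov–Safonov estimate [GT, Theorem 9.1 and Corollary 9.29] thus bound $U_\delta$ in $C^\alpha(\overline\Omega)$ for some fixed $\alpha>0$. A subsequence converges uniformly to a function $U$ with $U=0$ on $\partial\Omega$ and $U(0)=\ell$.

Finally we verify (1). It suffices to consider a strict local maximum of $U-\varphi$ at a point $x$. Then $U_\delta-\varphi$ has local maxima at points $x_\delta\to x$, where

$$\Delta\varphi+(p-2)\operatorname{tr}\big(T_\delta(\nabla\varphi)D^2\varphi\big)\ge f-c_\delta.$$

Along a subsequence, $T_\delta(\nabla\varphi(x_\delta))$ converges to a positive semidefinite matrix $T$ with trace $1$.

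If $\nabla\varphi(x)\ne0$, then $T=e\otimes e$, where $e$ is the direction of $\nabla\varphi(x)$, and (1) follows. If $\nabla\varphi(x)=0$, write $T$ as a convex combination of matrices $e_i\otimes e_i$ with $|e_i|=1$. At least one $e_i$ then satisfies (1).

Local minima are treated in the same way. So $U$ is a viscosity solution with $U(0)=\ell$. ∎
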